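\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dimC}{\dim_{\mathrm C}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}
\title[Conformal Dimension and Measure Equivalence]{Conformal Dimension and Integrable Measure Equivalence of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conformal dimension of the boundary is an invariant of
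integrable measure equivalence among hyperbolic groups. More precisely, if
there is an $L^1$ coupling from a non-elementary hyperbolic group $\Gamma$ to
a non-elementary hyperbolic group $\Lambda$, then
$\dimC\partial\Gamma\le\dimC\partial\Lambda$. Nothing is assumed about either
boundary, and the exponent $1$ is optimal. We also obtain an obstruction
below this exponent. If a finitely generated non-amenable group has an $L^q$
coupling to $\Lambda$, where $0<q\le1$, then its first $\ell^p$-cohomology is
nonzero for every $p>\max\{\dimC\partial\Lambda,1/q\}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main results}

We first fix terminology. Each finitely generated group is given a finite
symmetric generating set. We write $e$ for the identity, $|x|$ for the word
length, and $d(x,y)=|x^{-1}y|$ for the word metric. Hyperbolic groups are
always assumed to be non-elementary.

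Two metrics $d_1,d_2$ on a set $Z$ are \emph{quasisymmetrically equivalent}
if, for some homeomorphism $\eta$ of $[0,\infty)$,
\[
 \frac{d_2(z,a)}{d_2(z,b)}\le\eta\!\left(\frac{d_1(z,a)}{d_1(z,b)}\right)
 \qquad(z,a,b\in Z,\ z\ne b).
\]
A compact metric space is \emph{Ahlfors $Q$-regular} if it carries a Borel
measure that gives each ball of radius $r\le\diam Z$ mass comparable to $r^Q$.
For a hyperbolic group $\Gamma$, the (Ahlfors regular) \emph{conformal
dimension} $\dimC\partial\Gamma$ is the infimum of those $Q$ for which a
visual metric on $\partial\Gamma$ is quasisymmetrically equivalent to an
Ahlfors $Q$-regular metric. This number originates in the work of Pansu
\cite{P89a}. It is a quasi-isometry invariant, and it distinguishes many
groups with homeomorphic boundaries; see \cite{Bo97,M12,BK13,BK15}.

Measure equivalence is Gromov's measurable counterpart of quasi-isometry
\cite{G93}. Let $\Gamma$ and $\Lambda$ be finitely generated groups. A
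\emph{coupling from $\Gamma$ to $\Lambda$} is a standard $\sigma$-finite
measure space $(\Sigma,\mu)$ with commuting, free, measure-preserving actions
of $\Gamma$ and $\Lambda$, together with Borel fundamental domains $Y$ for
$\Gamma$ and $\Omega$ for $\Lambda$ such that $0<\mu(\Omega)<\infty$. This is
called a measure subgroup coupling in \cite{DKLMT22}. Every $\omega\in\Omega$
determines a map $\Phi_\omega:\Gamma\to\Lambda$ by the rule
\begin{equation}\label{eq:Phi}
 g^{-1}\omega\in\Phi_\omega(g)\,\Omega .
\end{equation}
For $q>0$, we speak of an \emph{$L^q$ coupling} if
\[
 \int_\Omega|\Phi_\omega(g)|^q\,d\mu(\omega)<\infty
 \qquad\text{for every }g\in\Gamma.
\]
The groups are \emph{$L^q$-measure equivalent} if there is an $L^q$ coupling
from $\Gamma$ to $\Lambda$ that is also an $L^q$ coupling from $\Lambda$ to
$\Gamma$. For $q=1$ this relation is called \emph{integrable measure
equivalence}.

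Integrability conditions were used by Shalom \cite{Sh00} to induce cohomology
classes, and integrable measure equivalence is known to retain some geometry.
It preserves growth and the asymptotic cones of nilpotent groups \cite{Au16}.
Among hyperbolic groups, there are rigidity theorems for real hyperbolic
lattices, due to Bader, Furman and Sauer \cite{BFS13}, and for virtually free
groups, due to Bowen \cite{Bow17}.

Results on invariants related to conformal dimension have required higher
moments. Marrakchi and de la Salle \cite{MS23} studied the critical exponent
for isometric actions on $L^p$-spaces under $L^p$-measure equivalence. Das
\cite{Das} showed that, among non-amenable groups, the vanishing of the first
$\ell^p$-cohomology is preserved by $L^q$-measure equivalence when $q\ge p$.
From this Das deduced the invariance of conformal dimension, for large $q$,
among hyperbolic Coxeter groups whose boundaries have the combinatorial
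Loewner property. Two questions are left open by these results.

\vspace{0.2cm}
\noindent\textit{\textbf{Question $1$.} Is conformal dimension an invariant
of integrable measure equivalence among all hyperbolic groups?}
\vspace{0.2cm}

\noindent\textit{\textbf{Question $2$.} Does conformal dimension obstruct
$L^q$ couplings when $q<1$?}
\vspace{0.2cm}

We answer Question~1 affirmatively.

\begin{theorem}\label{thm:main}
If two hyperbolic groups $\Gamma$ and $\Lambda$ are $L^1$-measure equivalent,
then $\dimC\partial\Gamma=\dimC\partial\Lambda$.
\end{theorem}

One consequence is that random groups pass through infinitely many classes of
integrable measure equivalence as the length of the relators grows.

\begin{corollary}\label{cor:random}
Fix a hyperbolic group $\Lambda$, a number of generators at least $2$, and a
density in $(0,1/16)$. The probability that a random group in Gromov's density
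model with relators of length $l$ is $L^1$-measure equivalent to $\Lambda$
tends to $0$ as $l\to\infty$.
\end{corollary}

\begin{proof}
By Mackay's theorem \cite{M12}, there is $c>0$ such that, with probability
tending to $1$, the random group is hyperbolic and its boundary has conformal
dimension at least $cl/\log l$. Apply Theorem~\ref{thm:main}.
\end{proof}

The first of the next two examples shows that the exponent in
Theorem~\ref{thm:main} cannot be lowered. In the second, the invariant is
explicit.

\medskip
\noindent\textit{Example 1: surface groups and free groups.}
Let $\Gamma$ and $\Lambda$ be torsion-free lattices in $\mathrm{PSL}_2(\R)$,
the first cocompact and the second not. Left and right translations make
$\mathrm{PSL}_2(\R)$ a coupling. It is well known that this is an
$L^q$-measure equivalence for every $q<1$; compare
\cite{Sh00,BFS13,DKLMT22}. Indeed, the part of $\Omega$ at depth about $t$ in
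a cusp has measure $O(e^{-t})$, and there $|\Phi_\omega(g)|=O(e^t)$ for fixed
$g$. In the opposite direction the corresponding functions are bounded. On
the other hand, $\dimC\partial\Gamma=1$ and $\dimC\partial\Lambda=0$.

\medskip
\noindent\textit{Example 2: Bourdon groups.}
For $m\ge5$ and $k\ge3$, let
\[
 \Gamma_{m,k}=\langle s_i,\ i\in\Z/m\Z\mid s_i^k,\ [s_i,s_{i+1}]\rangle .
\]
Each of these groups is hyperbolic with Menger curve boundary, and Bourdon
\cite{Bo97} proved that
\[
 \dimC\partial\Gamma_{m,k}
 =1+\frac{\log(k-1)}{\operatorname{arccosh}((m-2)/2)}.
\]
Thus two of them can be $L^1$-measure equivalent only if these numbers agree.

\medskip
Theorem~\ref{thm:main} is obtained by applying the following monotonicity
theorem in both directions.

\begin{theorem}\label{thm:monotone}
Let $\Gamma$ and $\Lambda$ be hyperbolic groups. If there is an $L^1$ coupling
from $\Gamma$ to $\Lambda$, then $\dimC\partial\Gamma\le\dimC\partial\Lambda$.
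\end{theorem}

The maps $\Phi_\omega$ need not be Lipschitz, and we do not extend them to the
boundary. Instead, we pull back an Ahlfors regular metric from
$\partial\Lambda$ by each $\Phi_\omega$ and average over $\omega$. This gives
a deterministic pseudometric on $\Gamma$ whose edge lengths are $p$-summable.
The summability rests on the relation between boundary metrics and
$\ell^p$-cohomology found by Bourdon and Pajot \cite{BP03}, and on the slow
growth of the resulting cocycles, for which see Bourdon \cite{Bo16}. As in
Bourdon and Kleiner \cite{BK15}, we turn summable edge lengths into test
functions for combinatorial modulus. The main work is to show that the
pseudometric does not collapse any curve in $\partial\Gamma$, with a bound that
is uniform over all curves of a given diameter.

\medskip
We turn to Question~2. For a finitely generated group $\Gamma$ and $p\ge1$,
the \emph{first $\ell^p$-cohomology} $\ell^pH^1(\Gamma)$ is the space of
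functions $f:\Gamma\to\R$ with
\[
 \|\nabla f\|_p^p:=\sum_{g\in\Gamma}\sum_{|s|=1}|f(gs)-f(g)|^p<\infty,
\]
taken modulo $\ell^p(\Gamma)+\R$. Put
$p(\Gamma)=\inf\{p\ge1:\ell^pH^1(\Gamma)\ne0\}$. Pansu \cite{P21} showed that a
coarse embedding into a hyperbolic group bounds this cohomological exponent
in terms of the conformal dimension of the target; see \cite{HMT20} for related
obstructions. For couplings, a fractional moment suffices.

\begin{theorem}\label{thm:fractional}
Let $\Gamma$ be a finitely generated non-amenable group, let $\Lambda$ be a
hyperbolic group, and let $0<q\le1$. If there is an $L^q$ coupling from
$\Gamma$ to $\Lambda$, then $\ell^pH^1(\Gamma)\ne0$ whenever
$p>\dimC\partial\Lambda$ and $p\ge1/q$. In particular,
\[
 p(\Gamma)\le\max\{\dimC\partial\Lambda,\,1/q\}.
\]
\end{theorem}

\begin{remark}
The equality $p(\Gamma)=\dimC\partial\Gamma$ holds for cocompact lattices in
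simple Lie groups of rank one \cite{P89b} and for the groups of Example~2
\cite{BP03}. For such $\Gamma$, the conclusion of Theorem~\ref{thm:monotone}
therefore holds for $L^q$ couplings as soon as $q>1/\dimC\partial\Gamma$. The
required moment decreases as the dimension increases.
\end{remark}

\subsection{A modulus estimate implies Theorem~\ref{thm:monotone}}
\label{subsec:reduction}

Let $\Gamma$ be a one-ended hyperbolic group, and fix a visual metric on
$\partial\Gamma$. This space is connected and locally connected
\cite{BM91,Sw96}, so it contains nonconstant curves. For $t>0$, let
$\mathcal F_t$ be the family of curves in $\partial\Gamma$ of diameter at least
$t$. For each $r>0$, fix a maximal $r$-separated set
$N_r\subset\partial\Gamma$. The \emph{combinatorial $p$-modulus} is
\[
 \Mod_p(\mathcal F_t,r)=\inf_\sigma\sum_{z\in N_r}\sigma(z)^p,
\]
where $\sigma:N_r\to[0,\infty)$ ranges over the functions satisfying
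\[
 \sum_{z\in N_r:\ B(z,r)\cap\gamma\ne\varnothing}\sigma(z)\ge1
 \qquad\text{for every }\gamma\in\mathcal F_t .
\]
We use two known results.

\begin{enumerate}
\item[(A)] (Keith--Kleiner and Carrasco Piaggio; see \cite{CP13} and
\cite[Section~3]{BK13}.) Let $\Gamma$ be a one-ended hyperbolic group and let
$p>1$. If $\Mod_p(\mathcal F_t,r)\to0$ as $r\to0$ for every $t>0$, then
$\dimC\partial\Gamma\le p$.
\item[(B)] (Carrasco Piaggio \cite{CP14}.) The conformal dimension of the
boundary of a hyperbolic group is the maximum of $\dimC\partial\Gamma_0$ over
the one-ended vertex groups $\Gamma_0$ of its Dunwoody--Stallings
decomposition, all of which are hyperbolic. It is $0$ if there are no such
vertex groups.
\end{enumerate}

What we prove is the following estimate.

\begin{theorem}\label{thm:modulus}
Let $\Gamma$ be a one-ended hyperbolic group with an $L^1$ coupling to a
hyperbolic group $\Lambda$. If $p\ge1$ and $p>\dimC\partial\Lambda$, then
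\[
 \lim_{r\to0}\Mod_p(\mathcal F_t,r)=0\qquad\text{for every }t>0.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
An $L^1$ coupling from $\Gamma$ to $\Lambda$ restricts to an $L^1$ coupling
from any finitely generated subgroup $\Gamma_0$, because a suitable union of
translates of $Y$ is a fundamental domain for $\Gamma_0$. By (B), we may
therefore assume that $\Gamma$ is one-ended.

For small $t$ the family $\mathcal F_t$ is nonempty, and then
$\Mod_1(\mathcal F_t,r)\ge1$ for all $r$. Hence Theorem~\ref{thm:modulus}
cannot apply with $p=1$, which means that $\dimC\partial\Lambda\ge1$. Now
Theorem~\ref{thm:modulus} and (A) give $\dimC\partial\Gamma\le p$ for every
$p>\dimC\partial\Lambda$.
\end{proof}

\medskip
The remaining sections are arranged as follows. In Section~\ref{sec:metric}
we construct the averaged pseudometric and bound its edge lengths. In
Section~\ref{sec:paths} we show that it separates the endpoints of independent
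random paths. Theorem~\ref{thm:modulus} is proved in
Section~\ref{sec:modulus}, and Theorem~\ref{thm:fractional} in
Section~\ref{sec:fractional}.

Section~\ref{sec:paths} is the only place where a full first moment is needed.
We have not determined whether, for hyperbolic $\Gamma$ and $q<1$, the number
$p(\Gamma)$ in Theorem~\ref{thm:fractional} can always be replaced by
$\dimC\partial\Gamma$.

\section{Averaged boundary metrics}\label{sec:metric}

In this section $\Gamma$ is an infinite finitely generated group with a
coupling to a hyperbolic group $\Lambda$. Subsection~\ref{subsec:maps} records
the counting properties of the maps $\Phi_\omega$,
Subsection~\ref{subsec:shadows} proves a summability estimate in $\Lambda$,
and Subsection~\ref{subsec:average} carries it over to $\Gamma$.

\subsection{Couplings as random maps}\label{subsec:maps}

Normalize $\mu$ so that $\mu(\Omega)=1$. For $g\in\Gamma$ and
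$\omega\in\Omega$, let $g\cdot\omega$ be the unique point of $\Omega$ in the
$\Lambda$-orbit of $g\omega$. This defines a measure-preserving action of
$\Gamma$ on $(\Omega,\mu)$, and \eqref{eq:Phi} becomes
\begin{equation}\label{eq:return}
 g^{-1}\omega=\Phi_\omega(g)\,(g^{-1}\cdot\omega).
\end{equation}
Since the two actions on $\Sigma$ commute, $\Phi_\omega(e)=e$ and
\begin{equation}\label{eq:cocycle}
 \Phi_\omega(gh)=\Phi_\omega(g)\,\Phi_{g^{-1}\cdot\omega}(h).
\end{equation}
In particular,
\begin{equation}\label{eq:increments}
 d(\Phi_\omega(g),\Phi_\omega(gh))=|\Phi_{g^{-1}\cdot\omega}(h)|,
 \qquad
 \Phi_{g\cdot\omega}(g)=\Phi_\omega(g^{-1})^{-1}.
\end{equation}

The fibers of $\Phi_\omega$ need not have bounded size. To deal with this, list
the sets $\Omega\cap gY$, $g\in\Gamma$, as $\Omega_1,\Omega_2,\ldots$, in such a
way that $\mu(\Omega_1)>0$. They partition $\Omega$, and each of them meets
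every $\Gamma$-orbit in $\Sigma$ at most once.

\begin{lemma}\label{lem:injective}
For every $j\ge1$ and $\omega\in\Omega$, the map $\Phi_\omega$ is injective on
$\{g\in\Gamma:g^{-1}\cdot\omega\in\Omega_j\}$. Moreover, for every
$\lambda\in\Lambda$,
\begin{equation}\label{eq:transport}
 \sum_{g\in\Gamma}\mu\{\omega\in\Omega_j:\Phi_\omega(g)=\lambda\}\le1.
\end{equation}
\end{lemma}

\begin{proof}
If $\Phi_\omega(g)=\lambda$ and $g^{-1}\cdot\omega\in\Omega_j$, then
$g^{-1}(\lambda^{-1}\omega)\in\Omega_j$ by \eqref{eq:return}. At most one $g$
has this property, which proves the first assertion. In the term of
\eqref{eq:transport} indexed by $g$, replace $\omega$ by $g\cdot\omega$. By
\eqref{eq:increments}, the sum becomes
\[
 \int_\Omega\#\{g:g\cdot\omega\in\Omega_j,\
 \Phi_\omega(g^{-1})=\lambda^{-1}\}\,d\mu(\omega).
\]
The integrand is at most $1$ by the first assertion.
\end{proof}

\subsection{Shadows and summability}\label{subsec:shadows}

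Let $G$ be a hyperbolic group. The Gromov product
$(x|y)=\frac12(|x|+|y|-d(x,y))$ is $1$-Lipschitz in each variable, and
\begin{equation}\label{eq:product-basic}
 |x|-d(x,y)\le(x|y)\le\min\{|x|,|y|\}.
\end{equation}
It extends in the usual way to $G\cup\partial G$. There are constants
$\delta\ge1$ and $\varepsilon>0$ with the following standard properties; see
\cite[Chapter~III.H]{BH99} and \cite[Chapter~2]{BS07}.

\begin{enumerate}
\item[(H1)] $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ for all
$x,y,z\in G\cup\partial G$.
\item[(H2)] On a geodesic joining $x,y\in G$, a vertex $v$ nearest to $e$
satisfies $|v|\le(x|y)+\delta$.
\item[(H3)] There is a map $\pi:G\to\partial G$ with
$(x|\pi(x))\ge|x|-\delta$. If $(z_k)$ is a geodesic ray from $e$ to
$z\in\partial G$, then $(z_k|z)\ge k-\delta$.
\item[(H4)] If $y_0,\ldots,y_N\in G\cup\partial G$ and $y_0\ne y_N$, then
\[
 e^{-\varepsilon(y_0|y_N)}\le4\sum_{i<N}e^{-\varepsilon(y_i|y_{i+1})}.
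\]
\end{enumerate}
A visual metric with parameter $\varepsilon$ is a metric on $\partial G$
comparable to $e^{-\varepsilon(\cdot|\cdot)}$. Every visual metric is doubling
and uniformly perfect.

We apply this to $G=\Lambda$. Fix
\[
 p\ge1,\qquad p>\dimC\partial\Lambda.
\]
Choose $Q<p$ and an Ahlfors $Q$-regular metric $\varrho$ on $\partial\Lambda$
that is quasisymmetrically equivalent to a visual metric. Define a pseudometric
on $\Lambda$ by
\[
 D(x,y)=\varrho(\pi(x),\pi(y)).
\]
The next lemma is a form of the estimates in \cite{BP03,Bo16}. What matters
for us is that the bound is linear in $|\lambda|$, whereas the triangle
inequality alone would give $|\lambda|^p$.

\begin{lemma}\label{lem:energy}
There is a constant $C_0$ such that
\[
 \sum_{x\in\Lambda}D(x,x\lambda)^p\le C_0(1+|\lambda|)
 \qquad\text{for every }\lambda\in\Lambda.
\]
\end{lemma}

\begin{proof}
For $v\in\Lambda$, put
\[
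 S(v)=\{z\in\partial\Lambda:(v|z)\ge|v|-2\delta\},
 \qquad w(v)=\diam_\varrho S(v).
\]

\medskip
\noindent{\itshape Claim 1. The function $w$ belongs to $\ell^p(\Lambda)$.\par}
\medskip

By (H1) and (H3),
\[
 \{z:(z|\pi(v))\ge|v|\}\subset S(v)\subset\{z:(z|\pi(v))\ge|v|-3\delta\}.
\]
Thus $S(v)$ lies between two visual balls centered at $\pi(v)$, with radii
comparable to $e^{-\varepsilon|v|}$. By quasisymmetry, there is $H\ge1$,
independent of $v$, such that $\varrho(\pi(v),z)\le H\varrho(\pi(v),z')$ for
$z\in S(v)$ and $z'\notin S(v)$. Hence $S(v)$ contains the open $\varrho$-ball
with center $\pi(v)$ and radius $w(v)/(2H)$.

If $|v|=|v'|=n$ and $S(v)$ meets $S(v')$, then $(v|v')\ge n-3\delta$, that is,
$d(v,v')\le6\delta$. The balls just found therefore have bounded overlap as $v$
runs over a sphere, and Ahlfors regularity gives
\[
 \sup_n\sum_{|v|=n}w(v)^Q<\infty.
\]
A quasisymmetric map of a bounded uniformly perfect space is H\"older
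continuous \cite[Chapter~11]{H01}, so $\max_{|v|=n}w(v)$ decays exponentially
in $n$. As $p>Q$, Claim~1 follows.

\medskip
\noindent{\itshape Claim 2. Every geodesic joining $x,y\in\Lambda$ has a vertex
$v$ with $D(x,y)\le w(v)$.\par}
\medskip

Take $v$ as in (H2). Since $v$ lies on the geodesic,
$(x|v)+(v|y)=(x|y)+|v|$. Together with $(v|y)\le|v|$, this gives
$(x|v)\ge(x|y)\ge|v|-\delta$. Also $(x|\pi(x))\ge|x|-\delta\ge|v|-\delta$. By
(H1), $\pi(x)\in S(v)$. In the same way $\pi(y)\in S(v)$, and Claim~2 follows.

\medskip
Let $v_0,\ldots,v_{|\lambda|}$ be a geodesic from $e$ to $\lambda$. Its
translate by $x$ joins $x$ to $x\lambda$, so the two claims give
\[
 \sum_{x}D(x,x\lambda)^p\le\sum_{i=0}^{|\lambda|}\sum_xw(xv_i)^p
 =(1+|\lambda|)\,\|w\|_p^p. \qedhere
\]
\end{proof}

\subsection{The averaged pseudometric}\label{subsec:average}

For $j\ge1$, define a bounded pseudometric on $\Gamma$ by
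\begin{equation}\label{eq:Delta}
 \Delta_j(g,g')=\int_{\Omega_j}D(\Phi_\omega(g),\Phi_\omega(g'))\,d\mu(\omega).
\end{equation}

\begin{proposition}\label{prop:summable}
If the coupling is $L^{1/p}$, then
\[
 \sum_{g\in\Gamma}\Delta_j(g,gh)^p<\infty
 \qquad\text{for all }j\ge1\text{ and }h\in\Gamma.
\]
\end{proposition}

\begin{proof}
Write $\alpha(g,\omega)=\Phi_\omega(g^{-1})^{-1}$. Replacing $\omega$ by
$g\cdot\omega$ in \eqref{eq:Delta} and using
\eqref{eq:cocycle}--\eqref{eq:increments}, we get
\[
 \Delta_j(g,gh)=\int_\Omega\mathbf 1_{\{g\cdot\omega\in\Omega_j\}}\,
 D\bigl(\alpha(g,\omega),\alpha(g,\omega)\Phi_\omega(h)\bigr)\,d\mu(\omega).
\]
By Lemma~\ref{lem:injective}, the map $g\mapsto\alpha(g,\omega)$ is injective
on $\{g:g\cdot\omega\in\Omega_j\}$. Minkowski's integral inequality in
$\ell^p(\Gamma)$ and Lemma~\ref{lem:energy} now yield
\begin{align*}
 \Bigl(\sum_g\Delta_j(g,gh)^p\Bigr)^{1/p}
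 &\le\int_\Omega\Bigl(\sum_{x\in\Lambda}D(x,x\Phi_\omega(h))^p\Bigr)^{1/p}
 d\mu(\omega)\\
 &\le C_0^{1/p}\int_\Omega(1+|\Phi_\omega(h)|)^{1/p}\,d\mu(\omega)<\infty.
 \qedhere
\end{align*}
\end{proof}

\section{Images of random paths}\label{sec:paths}

This section gives a lower bound for $\Delta_1$. We keep the notation of
Section~\ref{sec:metric} and assume that the coupling is $L^1$.
Subsection~\ref{subsec:direction} shows that the image of a well-spread random
path settles on a direction at a linear rate. Subsection~\ref{subsec:overlap}
shows that two independent images have sublinear Gromov product.
Subsection~\ref{subsec:separation} compares the two rates.

Fix $A\ge1$ and $\beta>0$. An \emph{$(A,\beta)$-spread path of length $n$} is a
random sequence $\xi=(\xi_0,\ldots,\xi_n)$ in $\Gamma$ such that $\xi_0=e$,
$d(\xi_k,\xi_{k+1})\le1$, and
\begin{equation}\label{eq:spread}
 \PP[\xi_k=g]\le Ae^{-\beta k}\qquad(0\le k\le n,\ g\in\Gamma).
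\end{equation}
Let $\xi$ be such a path, let $\xi'$ have the same law, and let
$\omega\in\Omega$ have law $\mu$. We take these three to be independent and
write
\[
 x_k=\Phi_\omega(\xi_k),\qquad x_k'=\Phi_\omega(\xi_k'),\qquad
 \omega_k=\xi_k^{-1}\cdot\omega.
\]
By independence and invariance, each $\omega_k$ has law $\mu$. We use nothing
about the joint law of the $\omega_k$. For $\ell\ge1$, the function
\[
 W_\ell(\omega)=\max_{|h|\le\ell}|\Phi_\omega(h)|
\]
is integrable, and \eqref{eq:increments} gives
\begin{equation}\label{eq:steps}
 d(x_k,x_{k+i})\le W_\ell(\omega_k)\qquad(0\le i\le\ell,\ k+i\le n).
\end{equation}
All constants in this section may depend on $A$, $\beta$, and the data of
Section~\ref{sec:metric}. They do not depend on $n$ or on the law of $\xi$.

\subsection{Convergence of directions}\label{subsec:direction}

The image of a spread path must escape linearly because $\Lambda$ has at most
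exponential growth, while the first moment keeps its steps sublinear.

\begin{lemma}\label{lem:direction}
There is $a>0$ with the following property. For every $\theta>0$ there is
$m_0$ such that
\[
 \PP\bigl[\omega\in\Omega_1,\ (x_m|\pi(x_n))<am\bigr]\le\theta
 \qquad\text{whenever }m_0\le m\le n.
\]
\end{lemma}

\begin{proof}
Choose $b>0$ so that every ball of radius $R\ge0$ in $\Lambda$ has at most
$e^{bR}$ elements, and put $a=\beta/(8b)$. By \eqref{eq:spread} and
\eqref{eq:transport},
\[
 \PP[\omega\in\Omega_1,\ |x_k|\le4ak]
 \le Ae^{-\beta k}\sum_{|\lambda|\le4ak}\sum_{g}
 \mu\{\omega\in\Omega_1:\Phi_\omega(g)=\lambda\}
 \le Ae^{-\beta k/2}.
\]
Since $W_1$ is integrable, we can choose $m_0\ge\delta/(2a)$ so that
\[
 \sum_{k\ge m_0}\bigl(Ae^{-\beta k/2}+\mu\{W_1>2ak\}\bigr)\le\theta.
\]
Outside an event of probability at most $\theta$, the condition
$\omega\in\Omega_1$ then implies $|x_k|>4ak$ and $W_1(\omega_k)\le2ak$ for all
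$m\le k\le n$. In that case \eqref{eq:product-basic}, \eqref{eq:steps}, and
(H3) give
\[
 (x_k|x_{k+1})\ge2ak\quad(m\le k<n),\qquad (x_n|\pi(x_n))\ge2an.
\]
Apply (H4) to the chain $x_m,\ldots,x_n,\pi(x_n)$ to obtain
\[
 e^{-\varepsilon(x_m|\pi(x_n))}\le4\sum_{k\ge m}e^{-2\varepsilon ak}.
\]
After increasing $m_0$, the right side is at most $e^{-\varepsilon am}$.
\end{proof}

\subsection{Sublinear overlap}\label{subsec:overlap}

A path can make rapid progress along a geodesic of $\Lambda$ only while it is
close to that geodesic. The image of a spread path is rarely close to a
geodesic chosen independently of $\xi$, even if the choice depends on $\omega$.

\begin{lemma}\label{lem:overlap}
For every $\theta>0$ there is $m_1$ such that
\[
 \E\,(x_m|x_m')\le\theta m\qquad\text{whenever }m_1\le m\le n.
\]
\end{lemma}

\begin{proof}
Fix an integer $\ell\ge2\delta/\theta$. Write $W=W_\ell$, $y=x_m'$, and
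$u_k=(x_k|y)$, so that $u_0=0$. For $0\le k\le m$, consider the event
\[
 E_k=\{|x_k|-u_k\le W(\omega_k)+\delta\}.
\]

\medskip
\noindent{\itshape Claim 1. If $0\le i\le\ell$ and $k+i\le m$, then
$u_{k+i}\le u_k+\delta+W(\omega_k)\mathbf 1_{E_k}$.\par}
\medskip

On $E_k$ this follows from \eqref{eq:steps}, because the Gromov product is
$1$-Lipschitz. Off $E_k$, \eqref{eq:product-basic} gives
\[
 (x_k|x_{k+i})\ge|x_k|-W(\omega_k)>u_k+\delta.
\]
By (H1), $\min\{(x_k|x_{k+i}),u_{k+i}\}\le u_k+\delta$. Hence
$u_{k+i}\le u_k+\delta$, which proves Claim~1.

\medskip
\noindent{\itshape Claim 2. There are numbers $\tau_k\to0$, independent of
$m$, $n$, and the law of $\xi$, such that $\PP[E_k]\le\tau_k$.\par}
\medskip

Let $k,R,J\ge1$ be integers, and set
\[
 T=\{x\in\Lambda:|x|\le k^2,\ |x|-(x|y)\le R+\delta\}.
\]
We first count $T$. Fix a geodesic from $e$ to $y$. For $x\in T$, let $v$ be its
vertex with $|v|=\lfloor(x|y)\rfloor\le k^2$. Since $(v|y)=|v|$, property (H1)
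gives $(x|v)\ge|v|-\delta$, and so
\[
 d(x,v)\le|x|-|v|+2\delta\le R+3\delta+1.
\]
With $b$ as in the proof of Lemma~\ref{lem:direction}, it follows that
$\#T\le(k^2+1)e^{b(R+3\delta+1)}$.

On $E_k$, at least one of the following four events occurs:
\begin{gather*}
 W(\omega_k)>R,\qquad |x_k|>k^2,\qquad
 \omega_k\notin\Omega_1\cup\cdots\cup\Omega_J,\\
 x_k\in T\ \text{ and }\ \omega_k\in\Omega_1\cup\cdots\cup\Omega_J.
\end{gather*}
By \eqref{eq:steps}, $\E|x_k|\le k\,\E W_1$, so the second has probability at
most $\E W_1/k$. For the fourth, condition on $\omega$ and $\xi'$. This fixes
$T$ and leaves the law of $\xi$ unchanged. By Lemma~\ref{lem:injective}, the
event confines $\xi_k$ to a set of at most $J\,\#T$ elements. Using
\eqref{eq:spread}, we conclude that
\[
 \PP[E_k]\le\mu\{W>R\}+\frac{\E W_1}{k}+\sum_{j>J}\mu(\Omega_j)
 +J(k^2+1)e^{b(R+3\delta+1)}Ae^{-\beta k}.
\]
Let $\tau_k$ be the infimum of the right side over $R$ and $J$, and let
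$\tau_0=1$. Taking first $R$ and $J$ large, and then $k$ large, shows that
$\tau_k\to0$. This proves Claim~2.

\medskip
Since $W(\omega_k)$ has the law of the integrable function $W$,
\[
 \E\bigl[W(\omega_k)\mathbf 1_{E_k}\bigr]
 \le\tau_k':=\inf_{R>0}\Bigl(R\tau_k+\int_{\{W>R\}}W\,d\mu\Bigr),
 \qquad\tau_k'\longrightarrow0.
\]
Divide $[0,m]$ into consecutive intervals of length $\ell$, the last one
possibly shorter, and apply Claim~1 to each. We obtain
\[
 \frac{\E u_m}{m}\le\frac1m\sum_{i=0}^{\lceil m/\ell\rceil-1}
 (\delta+\tau'_{i\ell}).
\]
The right side tends to $\delta/\ell\le\theta/2$ as $m\to\infty$.
\end{proof}

\subsection{Separation of endpoints}\label{subsec:separation}

We use the two lemmas at a single time $m$, which stays fixed as $n$ grows.

\begin{proposition}\label{prop:separation}
There are $c>0$ and $n_0$ such that, for every $(A,\beta)$-spread path $\xi$ of
length $n\ge n_0$ and an independent copy $\xi'$,
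\[
 \E\,\Delta_1(\xi_n,\xi_n')\ge c.
\]
\end{proposition}

\begin{proof}
Put $\theta=\mu(\Omega_1)/6$, and let $a$ be given by
Lemma~\ref{lem:direction}. Fix $m>4\delta/a$ so large that
Lemma~\ref{lem:direction} applies with $\theta$ and Lemma~\ref{lem:overlap}
applies with $a\theta/2$. Let $n\ge n_0:=m$. By Markov's inequality,
$\PP[(x_m|x_m')>am/2]\le\theta$. Hence, with probability at least
$\mu(\Omega_1)-3\theta=\mu(\Omega_1)/2$, we have $\omega\in\Omega_1$ and
\[
 (x_m|\pi(x_n))\ge am,\qquad (x_m'|\pi(x_n'))\ge am,\qquad
 (x_m|x_m')\le am/2.
\]
On this event $(\pi(x_n)|\pi(x_n'))<am$. Otherwise two applications of (H1)
would give $(x_m|x_m')\ge am-2\delta>am/2$.

Pairs $z,z'\in\partial\Lambda$ with $(z|z')<am$ have visual distance bounded
below. As $\varrho$ induces the same compact topology, there is $c_1>0$ such
that $\varrho(z,z')\ge c_1$ for all such pairs. By Fubini's theorem,
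\[
 \E\,\Delta_1(\xi_n,\xi_n')
 =\E\bigl[\mathbf 1_{\{\omega\in\Omega_1\}}D(x_n,x_n')\bigr]
 \ge c_1\mu(\Omega_1)/2. \qedhere
\]
\end{proof}

\section{Proof of the modulus estimate}\label{sec:modulus}

We now prove Theorem~\ref{thm:modulus}. The test function at scale $r$ is built
from the values of $\Delta_1$ near the corresponding sphere of $\Gamma$.
Proposition~\ref{prop:summable} makes its $p$-norm small, and
Proposition~\ref{prop:separation} bounds its sum along each curve from below.

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
Let $d_\partial$ be the visual metric on $\partial\Gamma$, and denote its
parameter by $\beta$. For each $z\in\partial\Gamma$, fix a geodesic ray
$(z_k)_{k\ge0}$ from $e$ to $z$. Given $0<r<1$, define $n=n(r)$ by
\[
 e^{-\beta(n+1)}<r\le e^{-\beta n}.
\]
By (H1) and (H3) for $\Gamma$, there is $K\ge1$, independent of $r$, such that
\begin{align}
 d_\partial(z,z')<2r\quad&\Longrightarrow\quad d(z_n,z_n')\le K,
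 \label{eq:near}\\
 z_k=z_k'\quad&\Longrightarrow\quad d_\partial(z,z')\le Ke^{-\beta k}.
 \label{eq:same}
\end{align}
Define
\[
 \sigma_r(z)=\sum_{|h|\le K}\Delta_1(z_n,z_nh),\qquad z\in N_r.
\]

\medskip
\noindent{\itshape Claim 1. As $r\to0$, we have
$\sum_{z\in N_r}\sigma_r(z)^p\to0$.\par}
\medskip

By \eqref{eq:same}, each fiber of the map $N_r\ni z\mapsto z_n$ is an
$r$-separated set of diameter at most $Ke^\beta r$. Since $\partial\Gamma$ is
doubling, these fibers have bounded size. Thus, with $C$ independent of $r$,
\[
 \sum_{z\in N_r}\sigma_r(z)^p\le C\sum_{|h|\le K}\ \sum_{|g|=n}\Delta_1(g,gh)^p.
\]
An $L^1$ coupling is $L^{1/p}$, so the right side is the $n$-th term of a
convergent series by Proposition~\ref{prop:summable}. This proves Claim~1.

\medskip
Fix $t>0$. For $\gamma\in\mathcal F_t$, write
$N_r(\gamma)=\{z\in N_r:B(z,r)\cap\gamma\ne\varnothing\}$.

\medskip
\noindent{\itshape Claim 2. There are $c,r_0>0$ such that
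$\sum_{z\in N_r(\gamma)}\sigma_r(z)\ge c$ for all $r<r_0$ and all
$\gamma\in\mathcal F_t$.\par}
\medskip

The open balls $B(z,r)$, $z\in N_r(\gamma)$, cover the connected set $\gamma$,
and each of them meets it. Hence any two points of $N_r(\gamma)$ are joined by
a chain of distinct points of $N_r(\gamma)$ with steps shorter than $2r$. By
\eqref{eq:near} and the triangle inequality for $\Delta_1$,
\begin{equation}\label{eq:chain}
 \max_{z,z'\in N_r(\gamma)}\Delta_1(z_n,z_n')
 \le\sum_{z\in N_r(\gamma)}\sigma_r(z).
\end{equation}

We next construct a spread path. Fix a point $o$ on $\gamma$, and put
$M=\lfloor t/(6r)\rfloor+1$. The function $d_\partial(o,\cdot)$ takes every
value in $[0,t/2]$ on $\gamma$. For $0\le i<M$, choose a point of $\gamma$ at
distance $3ri$ from $o$, and a point $z^i\in N_r(\gamma)$ at distance less than
$r$ from it. Then
\[
 d_\partial(z^i,z^j)\ge r|i-j|\qquad(0\le i,j<M).
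\]
Let $I$ be uniformly distributed on $\{0,\ldots,M-1\}$, and set $\xi_k=z_k^I$
for $0\le k\le n$. By \eqref{eq:same}, for $k\le n$ and $g\in\Gamma$ the number
of indices $i$ with $z_k^i=g$ is at most
\[
 1+Ke^{-\beta k}/r\le(1+K)e^{-\beta k}/r.
\]
Since $M\ge t/(6r)$, the path $\xi$ is $(A,\beta)$-spread with
$A=\max\{1,6(1+K)/t\}$. This constant depends on neither $r$ nor $\gamma$.

Let $c$ and $n_0$ be given by Proposition~\ref{prop:separation}. If $r$ is so
small that $n\ge n_0$, the left side of \eqref{eq:chain} is at least
$\E\,\Delta_1(\xi_n,\xi_n')\ge c$. This proves Claim~2.

\medskip
By Claim~2, the function $\sigma_r/c$ is a competitor in the definition of
$\Mod_p(\mathcal F_t,r)$ for $r<r_0$. Claim~1 now gives
$\Mod_p(\mathcal F_t,r)\to0$.
\end{proof}

\section{Couplings with a fractional moment}\label{sec:fractional}

This section contains the proof of Theorem~\ref{thm:fractional}. We show that
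if $\ell^pH^1(\Gamma)$ vanishes, then the maps $\Phi_\omega$ converge in
measure to a single random boundary point. The existence of such a point forces
$\Gamma$ to be amenable. Throughout, $g\to\infty$ means that $|g|\to\infty$.

\subsection{Pseudometrics with summable edge lengths}

If $\Gamma$ is non-amenable and $1\le p<\infty$, there is a constant $C$ such
that
\begin{equation}\label{eq:sobolev}
 \|f\|_p\le C\|\nabla f\|_p\qquad\text{for all }f\in\ell^p(\Gamma).
\end{equation}
For $p=1$ this is the functional form of the linear isoperimetric inequality.
The general case follows by applying it to $|f|^p$ and using H\"older's
inequality.

\begin{lemma}\label{lem:cauchy}
Let $\Gamma$ be finitely generated and non-amenable, with
$\ell^pH^1(\Gamma)=0$. Let $\Delta$ be a pseudometric on $\Gamma$ such that
$\sum_g\sum_{|s|=1}\Delta(g,gs)^p<\infty$. Then $\Delta(g,g')\to0$ as
$g,g'\to\infty$.
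\end{lemma}

\begin{proof}
Every function $f$ that is $1$-Lipschitz for $\Delta$ satisfies
$\|\nabla f\|_p<\infty$. It therefore has a limit $f(\infty)$ at infinity, and
$f-f(\infty)\in\ell^p(\Gamma)$.

We first show that $(\Gamma,\Delta)$ is totally bounded. If it is not, there are
$\theta>0$ and points $g_1,g_2,\ldots$ at mutual distances at least $2\theta$.
The functions
\[
 f_i=\max\{0,\theta-\Delta(\cdot,g_i)\}
\]
have disjoint supports, so $f_i(\infty)=0$ with at most one exception. For the
remaining indices, \eqref{eq:sobolev} gives $\|\nabla f_i\|_p\ge\theta/C$. But
each edge meets at most two of the supports, whence
\[
 \sum_i\|\nabla f_i\|_p^p\le2\sum_g\sum_{|s|=1}\Delta(g,gs)^p<\infty.
\]
This is impossible.

Now let $\theta>0$ be arbitrary. By total boundedness, there is $g_0$ such that
$\Delta(g,g_0)\le\theta$ for infinitely many $g$. The limit of
$\Delta(\cdot,g_0)$ at infinity is then at most $\theta$, and so
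$\limsup_{g,g'\to\infty}\Delta(g,g')\le2\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fractional}}

We need the amenability of the boundary action, due to Adams \cite{A94}; see
also \cite[Section~5.3]{BO08}. It provides Borel maps $z\mapsto\nu_n^z$ from
$\partial\Lambda$ to the probability measures on $\Lambda$ such that
\begin{equation}\label{eq:adams}
 \|\lambda_*\nu_n^z-\nu_n^{\lambda z}\|_{\ell^1(\Lambda)}\longrightarrow0
 \qquad\text{for all }\lambda\in\Lambda\text{ and }z\in\partial\Lambda.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:fractional}]
Let $p>\dimC\partial\Lambda$ and $p\ge1/q\ge1$, and suppose that
$\ell^pH^1(\Gamma)=0$. The coupling is $L^{1/p}$, so
Proposition~\ref{prop:summable} and Lemma~\ref{lem:cauchy} apply to every
$\Delta_j$. Thus the functions $\omega\mapsto\pi(\Phi_\omega(g))$ are Cauchy in
measure as $g\to\infty$, on each $\Omega_j$ and hence on $\Omega$. Let
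$\zeta:\Omega\to\partial\Lambda$ be their limit.

By \eqref{eq:transport}, $|\Phi_\omega(g)|\to\infty$ in measure as
$g\to\infty$. In view of (H3), the functions $\omega\mapsto\Phi_\omega(g)$
themselves converge in measure to $\zeta$ in the compact space
$\Lambda\cup\partial\Lambda$. Fix $h\in\Gamma$, and choose $g_i\to\infty$ such
that both $\Phi_\omega(g_i)$ and $\Phi_\omega(hg_i)$ converge to $\zeta(\omega)$
almost everywhere. Passing to the limit in
$\Phi_\omega(hg_i)=\Phi_\omega(h)\Phi_{h^{-1}\cdot\omega}(g_i)$ gives
\begin{equation}\label{eq:equivariant}
 \zeta(\omega)=\Phi_\omega(h)\,\zeta(h^{-1}\cdot\omega)
 \qquad\text{for almost every }\omega.
\end{equation}

Define probability densities $F_n$ on $(\Sigma,\mu)$ by
\[
 F_n(\lambda^{-1}\omega)=\nu_n^{\zeta(\omega)}(\lambda),
 \qquad\lambda\in\Lambda,\ \omega\in\Omega.
\]
By \eqref{eq:return},
$h^{-1}\lambda^{-1}\omega=(\Phi_\omega(h)^{-1}\lambda)^{-1}(h^{-1}\cdot\omega)$.
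Consequently,
\[
 \int_\Sigma|F_n(h^{-1}x)-F_n(x)|\,d\mu(x)
 =\int_\Omega\bigl\|\Phi_\omega(h)_*\nu_n^{\zeta(h^{-1}\cdot\omega)}
 -\nu_n^{\zeta(\omega)}\bigr\|_{\ell^1(\Lambda)}\,d\mu(\omega).
\]
This tends to $0$ by \eqref{eq:adams}, \eqref{eq:equivariant}, and dominated
convergence. Finally, put $f_n(g)=\int_{gY}F_n\,d\mu$. These are probability
measures on $\Gamma$, and
\[
 \sum_{g\in\Gamma}|f_n(h^{-1}g)-f_n(g)|
 \le\int_\Sigma|F_n(h^{-1}x)-F_n(x)|\,d\mu(x)\longrightarrow0
\]
for every $h\in\Gamma$. By Reiter's criterion $\Gamma$ is amenable, contrary to
the hypothesis. Hence $\ell^pH^1(\Gamma)\ne0$.
\end{proof}

\end{document}
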